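\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper, total={5.7in, 8in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Coexisting rational caustics in non-elliptic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many convex billiard tables have one rational caustic, whereas the presence of all of them is expected to characterize ellipses. Tabachnikov asked whether a table other than an ellipse can have two. We prove that any two rational rotation numbers are realized by caustics of a real-analytic non-elliptic table. We also prove that tables with infinitely many rational caustics are dense among smooth strictly convex tables. The main difficulty is aliasing: different caustics impose conditions on the same Fourier modes of the boundary. We overcome it by a Newton-Kantorovich argument in spaces of analytic functions, with an approximate inverse that consists of a finite Fourier block and a tail built from overlapping complex strips.
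\end{abstract}

\section{Introduction}

Our goal is to construct billiard tables that are not ellipses and nevertheless carry more than one rational caustic. Interest in such tables comes from the Birkhoff-Poritsky conjecture, according to which ellipses are the only integrable convex billiards.

By a \emph{table} we mean a bounded convex planar domain whose boundary is $C^\infty$ and has positive curvature. It is described by its support function $h$, which is $2\pi$-periodic and satisfies $R:=h+h''>0$. A table has a \emph{rational caustic} of rotation number $p/q\in(0,\frac12]$ if the billiard map has a smooth non-contractible invariant curve consisting of periodic points with that rotation number. We call the caustic \emph{convex} if the corresponding chords envelop a smooth strictly convex curve. An ellipse has a convex rational caustic for every $p/q<\frac12$, and a table with a rational caustic of rotation number $\frac12$ has constant width.

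When sufficiently many caustics are present, rigidity is known. It was shown in \cite{ADK} that a small perturbation of a nearly circular ellipse which keeps the caustics $1/q$ for all $q\geq3$ is again an ellipse. This was extended to arbitrary ellipses in \cite{KS}. For almost every ellipse it suffices to keep all rational caustics near the boundary \cite{Koval}. A global result for centrally symmetric tables was obtained in \cite{BM}.

A single caustic, on the other hand, is a flexible condition. Non-elliptic tables with a caustic of rotation number $\frac13$ were found in \cite{Innami}, and other periods were treated in \cite{BZ}. In \cite{KZ} it was proven that tables with one rational caustic are dense.

Much less is known between these extremes. Tabachnikov asked whether there are tables, other than ellipses, with rational caustics of two different rotation numbers, see \cite{BMMT}. Work on this question has concentrated on deformations of the circle and has aimed at rigidity, notably for the pairs $(\frac13,\frac12)$ in \cite{Zhang} and $(\frac1{2l+1},\frac12)$ in \cite{KK}. Perturbation theory for rational caustics near the circle is developed in \cite{RR,KRR}. We are not aware of an earlier non-elliptic example with two rational caustics. Our first result answers the question affirmatively for every pair of rotation numbers, and in the analytic category.

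\begin{theorem}\label{thm:two}
Let $0<p_1/q_1<p_2/q_2\leq\frac12$ be fractions in lowest terms and let $N=2q_1q_2+1$. For every sufficiently small $\varepsilon>0$ there is a table with real-analytic support function
\[
h(\theta)=1+\varepsilon\cos N\theta+O(\varepsilon^2)\qquad\text{(in every $C^k$-norm)}
\]
that has rational caustics of both rotation numbers. Each of them is convex, unless its rotation number is $\frac12$.
\end{theorem}

Since $N>1$ is odd, these tables are not centrally symmetric, so they are not ellipses. For example, there is a non-circular analytic curve of constant width on which every point is a vertex of a billiard triangle. Our second result shows that even infinitely many rational caustics say nothing about the shape of a table. It extends the density statement of \cite{KZ} from one caustic to infinitely many.

\begin{theorem}\label{thm:many}
Let $Q$ be an infinite set of positive integers. The tables that have a convex rational caustic of rotation number $1/q$ for infinitely many $q\in Q$ are $C^\infty$-dense in the space of all tables. For every $M$, the real-analytic tables with at least $M$ such caustics are $C^\infty$-dense as well.
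\end{theorem}

Our strategy is taken from the work of van der Aalst, van den Berg and Lessard \cite{ABL} on the suspension bridge equation. Following \cite{FHL}, they control the aliasing error of a nonlinear expression by combining analyticity on a strip with the discrete Poisson summation formula. They then pass from an approximate to a true solution by means of three bounds: $Y$ for the residual, $Z$ for the defect of an approximate inverse made of a finite block and a tail, and $W$ for the nonlinearity. In our problem aliasing is part of the equation itself. A periodic orbit samples the boundary at $q$ points, and a rational caustic exists when the aliased modes of a certain nonlinear expression vanish. We obtain the three bounds by hand, for small values of a parameter.

The new ingredient is the tail of the approximate inverse. The conditions for different caustics are posed in different coordinates on the boundary, so the linearized problem is far from diagonal at high frequencies. Each coordinate determines a complex strip around the boundary, and we correct each caustic on arcs where its own strip is the widest. On those arcs the changes of coordinates contract high derivatives, as in the standard estimates for transfer operators of expanding maps. We also use the generating function of Bialy and Mironov \cite{BM}, the Lagrangian Newton step of Levi and Moser \cite{LM}, Lazutkin's expansion \cite{Lazutkin}, and the classical correction of a cutoff by solving a $\bar\partial$-equation.

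In Section~\ref{sec:setup} we formulate the zero-finding problem and state the existence Theorem~\ref{thm:NK}. Approximate solutions are determined in Section~\ref{sec:approx}. The bounds that prove Theorem~\ref{thm:NK} are derived in Section~\ref{sec:bounds}, and Theorems~\ref{thm:two} and~\ref{thm:many} are deduced in Section~\ref{sec:results}. Section~\ref{sec:series} compares the method with a power series approach. Appendix~\ref{app:par} lists the parameters and Appendix~\ref{app:kappa} contains the computation of one coefficient.

\section{Setup and notation}\label{sec:setup}

Fix $p/q\in(0,\frac12]$ in lowest terms and put $\alpha:=\pi p/q$. Let $\varphi$ be an increasing diffeomorphism of $\mathbb{R}$ such that $\varphi(x)-x$ is $2\pi$-periodic, and define
\begin{equation}\label{eq:psi}
\psi(y):=\frac{\varphi(y+\alpha)+\varphi(y-\alpha)}2,\qquad
\delta(y):=\frac{\varphi(y+\alpha)-\varphi(y-\alpha)}2,\qquad
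\sigma:=\frac{\sin\delta}{\sin\alpha}.
\end{equation}
We write $f^\pm(x)=f(x\pm2\alpha)$. With the generating function $S(u,v)=2h(\frac{u+v}2)\sin\frac{v-u}2$ and its partial derivatives $S_1,S_2$, we set
\begin{equation}\label{eq:E}
E(h,\varphi):=S_2(\varphi^-,\varphi)+S_1(\varphi,\varphi^+)
=\int_{\psi(x-\alpha)}^{\psi(x+\alpha)}R(\theta)\sin\bigl(\theta-\varphi(x)\bigr)\,d\theta .
\end{equation}
The second equality holds because $h'(\theta)\sin(\theta-\varphi)-h(\theta)\cos(\theta-\varphi)$ is a primitive of the integrand. Note that $E$ is linear in $h$.

\begin{remark}\label{rem:geom}
A zero of $E$ yields a rational caustic. Indeed, let $\gamma(\theta)$ be the boundary point with outer normal $e(\theta)=(\cos\theta,\sin\theta)$, so that $\gamma'=Re'$. Then $E=0$ says that the chord from $\gamma(\psi(x-\alpha))$ to $\gamma(\psi(x+\alpha))$ has normal $e(\varphi(x))$. The two chords meeting at $\gamma(\psi(y))$ therefore both make the angle $\delta(y)\in(0,\pi)$ with the tangent. Hence $j\mapsto\gamma(\psi(y+2j\alpha))$ is a periodic billiard orbit of rotation number $p/q$ for every $y$. The envelope of the chords has support function
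\begin{equation}\label{eq:env}
\varphi(y-\alpha)\longmapsto h(\psi(y))\cos\delta(y)-h'(\psi(y))\sin\delta(y).
\end{equation}
\end{remark}

We introduce the grid average and the weighted orbit average
\[
Pf(y):=\frac1q\sum_{j=0}^{q-1}f\Bigl(y+\frac{2\pi j}q\Bigr),\qquad \LL n:=P[\sigma\cdot n\circ\psi].
\]
We have $Pf^\pm=Pf$, and $\LL$ depends on $\varphi$ only. The next lemma reduces the linearization of $E$ to the operator $\LL$. Part (b) is the identity of \cite{LM}.

\begin{lemma}\label{lem:id}
Let $E=E(h,\varphi)$, $a:=S_{12}(\varphi,\varphi^+)\varphi'(\varphi^+)'$ and $\mathcal{D}w:=a(w^+-w)-a^-(w-w^-)$. Here $S_{12}(\varphi,\varphi^+)=\frac12R(\psi)\sin\delta$, evaluated at $x+\alpha$.
\begin{itemize}
\item[(a)] $P[\varphi'E](y-\alpha)=2\sin\alpha\,(\LL h)'(y)$.
\item[(b)] $\varphi'D_\varphi E[\varphi'w]=\varphi'E'w+\mathcal{D}w$.
\item[(c)] Suppose that $\re a\geq c\sin\alpha$ and $|a|\leq C\sin\alpha$ on a horizontal strip. If $f$ is holomorphic and periodic there and $Pf=0$, then $\mathcal{D}w=f$ has a holomorphic periodic solution with $\sup|w|\leq C'q^3\sup|f|$, where $C'$ depends only on $c$ and $C$.
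\end{itemize}
\end{lemma}

\begin{proof}
For (a), differentiate $2\sin\alpha\cdot\sigma\, h\circ\psi=S(\varphi(y-\alpha),\varphi(y+\alpha))$, apply $P$, and shift the term containing $S_2$ by $-2\alpha$. For (b), note that $E'=D_\varphi E[\varphi']$. In $D_\varphi E[\varphi'w]-wD_\varphi E[\varphi']$ the terms with $S_{11}$ and $S_{22}$ cancel, and the remaining two give $\mathcal{D}w/\varphi'$.

For (c), the operator $Vf(x)=\frac1q\sum_{j=0}^{q-1}jf(x+2j\alpha)$ satisfies $(Vf)^+-Vf=f-Pf$. We take
\[
u=(Vf)^+,\qquad u_0=-\frac{P[u/a]}{P[1/a]},\qquad w=V\Bigl[\frac{u+u_0}a\Bigr].
\]
Then $a(w^+-w)=u+u_0$, so $\mathcal{D}w=u-u^-=f$. The bound follows from $\sup|Vf|\le q\sup|f|$ and $\sin\alpha\geq2/q$.
\end{proof}

We now consider a fixed number $M$ of caustics. The objects belonging to the $i$-th one carry the index $i$, as in $E_i$, $P_i$ and $\LL_i$. A bar refers to a real-analytic approximate solution $(\bar h,\bar\varphi_1,\dots,\bar\varphi_M)$. This approximate solution, and possibly the rotation numbers, depend on a parameter $\varepsilon$ that ranges over a set of positive numbers accumulating at $0$.

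The letters $c,C$ denote positive constants independent of $\varepsilon$. We write $f=\OO(t)$ if $f$ is $2\pi$-periodic, holomorphic and bounded by $Ct$ on a strip around $\mathbb{R}$ whose width is independent of $\varepsilon$. The symbol $O(t)$ has its usual pointwise meaning. A quantity is \emph{negligible} if it is $O(\varepsilon^J)$ for every $J$.

\begin{theorem}\label{thm:NK}
Let $\eta=\eta(\varepsilon)$ satisfy $c\varepsilon\leq\eta\leq\frac12$, with $\eta$ independent of $\varepsilon$ if $M>2$. Assume the following.
\begin{itemize}
\item[(H1)] $q_i\leq C/\varepsilon$, $\bar h=\OO(1)$ and $\bar\varphi_i'-1=\OO(\eta)$. On $\mathbb{R}$ we have $\bar R\geq c$ and $\bar\varphi_i'\geq c$.
\item[(H2)] $E_i(\bar h,\bar\varphi_i)=\OO(\varepsilon^J)$ for every $J$.
\item[(H3)] There are numbers $b_i\in[c,C]$ and smooth $2\pi$-periodic functions $\chi_i\geq0$, with $P_i\chi_i=1$ and $\|\chi_i\|_{C^1}\leq C$, such that the \emph{widths} $\omega_i:=b_i\,\bar\psi_i'\circ\bar\psi_i^{-1}$ satisfy
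\[
\omega_i\leq(1-\eta)\,\omega_j\quad\text{on }\bar\psi_j(\supp\chi_j),\qquad\text{for all } i\neq j.
\]
\item[(H4)] Fix $i$ and an integer $k\neq0$. For those small $\varepsilon$ for which $q_i$ divides $k$, there is a function $n_{ik}=\OO(\varepsilon^{-1})$ with
\[
\bar\LL_in_{ik}=e^{\ii ky}+\const+\OO(\varepsilon),\qquad \bar\LL_jn_{ik}=\const+\OO(\varepsilon)\quad(j\neq i).
\]
No uniformity in $k$ is required.
\end{itemize}
Then for all small $\varepsilon$ there are real-analytic $h,\varphi_1,\dots,\varphi_M$ with $E_i(h,\varphi_i)=0$ for all $i$, such that $h-\bar h$ and $\varphi_i-\bar\varphi_i$ are negligible in every $C^k(\mathbb{R})$. Moreover, this solution has the following property.
\begin{itemize}
\item[(S)] For all trigonometric polynomials $g_i=P_ig_i$, $1\le i\le M$, there is an analytic periodic function $n$ with $\LL_in=g_i+\const$ for all $i$.
\end{itemize}
\end{theorem}

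Here and below, the additive constants may depend on the index of the caustic.

\section{Determining the approximate solutions}\label{sec:approx}

\subsection{Aliasing error}

We start with the one-dimensional form of the aliasing estimate in \cite{FHL,ABL}.

\begin{lemma}\label{lem:alias}
Let $f=\sum_kf_ke^{\ii ky}$ be holomorphic with $|f|\leq C_\rho$ for $|\im y|\leq\rho$. Then
\[
Pf=\sum_{j\in\mathbb{Z}}f_{jq}e^{\ii jqy},\qquad\text{and}\qquad |Pf-f_0|\leq\frac{2C_\rho}{e^{q\rho/2}-1}\quad\text{for }|\im y|\leq\frac\rho2 .
\]
\end{lemma}

\begin{proof}
Summing a geometric progression shows that $P$ fixes $e^{\ii ky}$ if $q$ divides $k$, and annihilates it otherwise. Shifting the contour in the integral for $f_k$ gives $|f_k|\leq C_\rho e^{-|k|\rho}$. We sum this over the nonzero multiples of $q$.
\end{proof}

At the circle $\LL_i=P_i$. Every common multiple of $q_1$ and $q_2$ then gives two conditions on a single Fourier coefficient, so the linearized problem has an infinite-dimensional cokernel. We remove this degeneracy by moving away from the circle.

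\subsection{Two caustics near the circle}

Let $p_i/q_i$ and $N$ be as in Theorem~\ref{thm:two}, and put $t_i:=\cot\alpha_i$. Then $t_1>t_2\geq0$, $q_1\geq3$ and $N\alpha_i\equiv\alpha_i \pmod{2\pi}$. We consider functions of the form
\begin{equation}\label{eq:first}
h=1+\varepsilon\cos N\theta+\OO(\varepsilon^2),\qquad
\varphi_i=x-\varepsilon(N-1)\frac{t_i}{\sin\alpha_i}\sin Nx+\OO(\varepsilon^2).
\end{equation}
By \eqref{eq:psi} we have, up to $\OO(\varepsilon^2)$,
\begin{equation}\label{eq:first2}
\begin{gathered}
\psi_i=y-\varepsilon(N-1)t_i^2\sin Ny,\qquad \delta_i=\alpha_i-\varepsilon(N-1)t_i\cos Ny,\\
\sigma_i=1-\varepsilon(N-1)t_i^2\cos Ny .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:low}
Let $g_i=P_ig_i$, $i=1,2$, be trigonometric polynomials. There are trigonometric polynomials $n_0,n_1$ such that, for all $\varphi_i$ of the form \eqref{eq:first},
\[
\LL_i(n_0+\varepsilon^{-1}n_1)=g_i+\const+\OO(\varepsilon),\qquad i=1,2 .
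\]
If no nonzero common multiple of $q_1$ and $q_2$ is a frequency of $g_1$ or $g_2$, we may take $n_1=0$.
\end{lemma}

\begin{proof}
By linearity and conjugation it suffices to treat a single frequency $k>0$. We have $\LL_ie^{\ii k\theta}=P_ie^{\ii ky}+\OO(\varepsilon)$, which settles the case where only one $q_i$ divides $k$.

Suppose both do. Let $l=k+N$ and $n=e^{\ii l\theta}$. Since $l\equiv1\pmod{q_i}$ we have $P_in=0$, and \eqref{eq:first2} gives
\begin{align*}
\LL_in&=-\varepsilon(N-1)t_i^2\,P_i[n\cos Ny+n'\sin Ny]+\OO(\varepsilon^2)\\
&=\tfrac12\varepsilon(N-1)t_i^2\,P_i\bigl[(l-1)e^{\ii ky}-(l+1)e^{\ii(k+2N)y}\bigr]+\OO(\varepsilon^2).
\end{align*}
The frequency $k+2N\equiv2\pmod{q_i}$ is annihilated by $P_i$ unless $q_i=2$, and in that case $t_i=0$. Thus $e^{\ii k\theta}$ and $\varepsilon^{-1}e^{\ii l\theta}$ are mapped, up to $\OO(\varepsilon)$, to $(1,1)e^{\ii ky}$ and to a nonzero multiple of $(t_1^2,t_2^2)e^{\ii ky}$. These two vectors are linearly independent.
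\end{proof}

\begin{lemma}\label{lem:formal}
There are $\bar h,\bar\varphi_1,\bar\varphi_2$ of the form \eqref{eq:first} that satisfy (H2).
\end{lemma}

\begin{proof}
Start with \eqref{eq:first} without remainders. By \eqref{eq:E} and \eqref{eq:first2}, the term of order zero in $E_i$ vanishes, and the coefficient of $\varepsilon$ is
\[
2(N-1)t_i\sin^2\alpha_i\,\sin Nx+(1-N^2)\int_{-\alpha_i}^{\alpha_i}\cos N(x+t)\sin t\,dt .
\]
The integral equals $\sin2\alpha_i\,\sin Nx/(N+1)$, so this coefficient vanishes too.

Suppose that $h$ and $\varphi_i-x$ are polynomials in $\varepsilon$ whose coefficients are real trigonometric polynomials, that \eqref{eq:first} holds, and that $E_i=\OO(\varepsilon^J)$ for some $J\geq2$. By Lemma~\ref{lem:id}(a),
\[
\LL_ih=\const+\varepsilon^Jg_i+\OO(\varepsilon^{J+1})
\]
with real trigonometric polynomials $g_i=P_ig_i$. Take real $n_0,n_1$ from Lemma~\ref{lem:low} and put $n=-\varepsilon^Jn_0-\varepsilon^{J-1}n_1$. In the first step, $J=2$, the $g_i$ contain only the frequencies $0$ and $\pm2N$. As $q_1$ does not divide $2N$, we have $n_1=0$ in that step. Hence always $n=\OO(\varepsilon^{J'})$ with $J'=\max\{2,J-1\}$.

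Let $f_i=\varphi_i'E_i(h+n,\varphi_i)=\OO(\varepsilon^{J'})$. By Lemma~\ref{lem:id}(a) we have $P_if_i=\OO(\varepsilon^{J+1})$. We solve $\mathcal{D}_iw_i=P_if_i-f_i$ by part (c), so that $w_i=\OO(\varepsilon^{J'})$. Part (b) and Taylor's formula give
\[
E_i(h+n,\varphi_i+\varphi_i'w_i)=P_if_i/\varphi_i'+E_i'w_i+\OO(\varepsilon^{2J'})=\OO(\varepsilon^{J+1}),
\]
because $2J'\geq J+1$. By the formulas in part (c), the Taylor coefficients of $\varphi_i'w_i$ in $\varepsilon$ are real trigonometric polynomials. Truncating after order $J$ completes the induction step.

Each Taylor coefficient is changed only finitely often, so we obtain formal power series that solve $E_1=E_2=0$. We truncate these at an order $J(\varepsilon)$. If $J(\varepsilon)\to\infty$ sufficiently slowly as $\varepsilon\to0$, then \eqref{eq:first} and (H2) hold on the strip $|\im y|<1$.
\end{proof}

\subsection{A caustic near the boundary}

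Let $h$ be the support function of a fixed analytic table. The Lazutkin parametrization $\varphi_\infty$ is the lift of an analytic circle diffeomorphism determined by
\[
R(\varphi_\infty)\,G^3=\lambda,\qquad G:=\varphi_\infty',\qquad\varphi_\infty(0)=0,
\]
with a constant $\lambda>0$. We need the following version of Lazutkin's expansion.

\begin{lemma}\label{lem:laz}
For the rotation number $1/q$ and $\varepsilon=\alpha=\pi/q$, there is $\bar\varphi=\varphi_\infty+\OO(\varepsilon^2)$ such that $E(h,\bar\varphi)=\OO(\varepsilon^J)$ for every $J$, and
\begin{equation}\label{eq:kappa}
\bar\psi'\circ\bar\psi^{-1}=G\circ\varphi_\infty^{-1}\cdot\bigl(1+\varepsilon^2\kappa+O(\varepsilon^4)\bigr)\qquad\text{on }\mathbb{R}.
\end{equation}
The function $\kappa$ depends only on $h$. There is a universal polynomial $\mathcal{P}$ such that
\begin{equation}\label{eq:kappaprime}
\kappa'=(G\circ\varphi_\infty^{-1})^2\Bigl(-\frac4{45}\frac{R'''}R+\mathcal{P}\Bigl(\frac{R'}R,\frac{R''}R\Bigr)\Bigr).
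\end{equation}
\end{lemma}

\begin{proof}
We regard $\alpha$ as a free small parameter. For every analytic $\varphi$, the expression \eqref{eq:E} is analytic and odd in $\alpha$, and
\[
E(h,\varphi)=\frac{2\alpha^3}{3\varphi'}\bigl(R(\varphi)\varphi'^3\bigr)'+\OO(\alpha^5).
\]
Thus $E(h,\varphi_\infty)=\OO(\alpha^5)$. Furthermore $\int_0^{2\pi}\varphi'E\,dx=0$, by the proof of Lemma~\ref{lem:id}(a) with the integral in place of $P$.

Suppose that $\varphi=\varphi_\infty+\OO(\alpha^2)$ is a polynomial in $\alpha^2$ and that $E=\alpha^JE^{[J]}+\OO(\alpha^{J+2})$, with $J\geq5$ odd. Then $GE^{[J]}$ has mean zero, so
\begin{equation}\label{eq:wJ}
2\lambda w_J''=-GE^{[J]}
\end{equation}
has a periodic solution. We add $\alpha^{J-3}\varphi'w_J$ to $\varphi$. Since $\mathcal{D}w=2\lambda\alpha^3w''+\OO(\alpha^4)$, Lemma~\ref{lem:id}(b) shows that this cancels the term of order $J$. The quadratic error is $\OO(\alpha^{3+2(J-3)})=\OO(\alpha^{J+2})$. By oddness, the new residual is $\OO(\alpha^{J+2})$.

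All coefficients of the resulting formal series are holomorphic on one strip, and we truncate as in Lemma~\ref{lem:formal}. By \eqref{eq:psi} we have $\bar\psi(y)=\varphi_\infty(y+\alpha^2\zeta(y))+\OO(\alpha^4)$, where $\zeta=w_5+G'/(2G)$. This gives \eqref{eq:kappa} with $\kappa\circ\varphi_\infty=\zeta'$. Formula \eqref{eq:kappaprime} is derived in Appendix~\ref{app:kappa}.
\end{proof}

\section{Bounds}\label{sec:bounds}

In this section we prove Theorem~\ref{thm:NK}. We assume (H1)--(H4) and take $\varepsilon$ small. By (H1) and \eqref{eq:psi} we have $\bar\psi_i'-1=\OO(\eta)$ and $\bar\delta_i/\alpha_i-1=\OO(\eta)$, hence $\bar\sigma_i-1=\OO(\eta)$. On $\mathbb{R}$ we have $c\alpha_i\leq\bar\delta_i\leq\pi-c$, so $\bar\sigma_i$ is bounded away from zero.

\subsection{Computing $Y$}

Let $r:=\varepsilon^2$, and for $s\in[r/2,r]$ let $U_i(s):=\{|\im y|<b_is\}$. An integer $\ell\geq3$, independent of $\varepsilon$, is fixed in \eqref{eq:ell} below.

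We call $(\varphi_1,\dots,\varphi_M)$ \emph{$s$-admissible} if each $\varphi_i-\bar\varphi_i$ is periodic, real on $\mathbb{R}$, holomorphic on $U_i(s)$, and bounded there by $\varepsilon^2$ together with its first $\ell+2$ derivatives. In that case the values of $\psi_i$, $\psi_i'$ and $\sigma_i$ at $y\in U_i(s)$ differ by $O(\varepsilon^2)$ from those of $\bar\psi_i$, $\bar\psi_i'$ and $\bar\sigma_i$ at $\re y$. In particular $\re\psi_i'\geq c$, so $\psi_i$ is bi-Lipschitz. Integrating $\psi_i'$ along vertical segments, we find
\begin{equation}\label{eq:H}
\psi_i(U_i(s))=\{\theta:|\im\theta|<H_i(\re\theta)\},\qquad H_i=s\,\omega_i\,(1+O(\varepsilon^2)).
\end{equation}
The support function will be defined on the union
\[
\Omega(s):=\bigcup_i\psi_i(U_i(s)).
\]
We call $(h,\varphi_1,\dots,\varphi_M)$ \emph{$s$-admissible} if, in addition, $h-\bar h$ is periodic, real on $\mathbb{R}$, holomorphic on $\Omega(s)$, and bounded there by $\varepsilon^2$ together with three derivatives. Then $E_i$ is holomorphic on $U_i(s)$, since it involves $h$ and $h'$ only at $\psi_i(x\pm\alpha_i)$. Lemma~\ref{lem:id}(c) applies on $U_i(s)$ as well. We define
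\[
Y:=\max_i\sup_{U_i(s)}|E_i(h,\varphi_i)| .
\]
The approximate solution is $r$-admissible, and by (H2) its residual $Y_0$ is negligible.

\subsection{Computing $Z$}

Fix $s$-admissible $\varphi_i$, and write $U_i$ and $\Omega$ for the corresponding domains. All estimates in this subsection are uniform in this choice. There is a constant $C_0$, independent of $\ell$, such that $|\sigma_i(y)/\sigma_j(y')|\leq1+C_0\eta$ for $y\in U_i$ and $y'\in U_j$. We choose $\ell$ such that
\begin{equation}\label{eq:ell}
(M-1)(1+C_0\eta)(1-\eta/2)^{\ell-2}\leq1-\eta .
\end{equation}
For $M\leq2$ any $\ell\geq2C_0+6$ will do. For $M>2$ such an $\ell$ exists because $\eta$ is constant.

For a periodic function $f$ on $\Gamma=U_i$ or $\Gamma=\Omega$, we set
\[
\|f\|_\Gamma:=\frac1r\int_{\Gamma/2\pi\mathbb{Z}}|f|\,dA ,
\]
where $dA$ is area measure. If $f$ is holomorphic, the mean value property gives
\begin{equation}\label{eq:mean}
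\int_0^{2\pi}|f(x)|\,dx\leq C\|f\|_\Gamma,\qquad |f(y)|\leq\frac{Cr\,\|f\|_\Gamma}{\operatorname{dist}(y,\partial\Gamma)^2}.
\end{equation}
Let $X$ be the Banach space of periodic holomorphic functions $m$ on $\Omega$ with $\|m\|_\Omega<\infty$. Let $\hat X$ be the Banach space of tuples $f=(f_i)$, where $f_i=P_if_i$ is holomorphic on $U_i$, with norm
\[
\|f\|:=\sum_ib_i^{\ell-2}\|f_i\|_{U_i}.
\]

The operator $\Lambda n:=n+n'$ commutes with each $P_i$ and is injective on periodic functions. For $m\in X$, the periodic solution of $\Lambda n=m$ is $n(x)=\int_0^\infty e^{-t}m(x-t)\,dt$ on $\mathbb{R}$. It continues holomorphically to $\Omega$, with $|n(x+\ii t)|\leq|n(x)|+\bigl|\int_0^t|m(x+\ii t')|\,dt'\bigr|$. By \eqref{eq:mean}, $\Lambda^{-1}$ is therefore bounded on $X$, uniformly in $\varepsilon$.

We look for an approximate right inverse of
\[
\MM:X\times\mathbb{C}^M\to\hat X,\qquad \MM(m,\beta)_i:=\Lambda^\ell\LL_i\Lambda^{-\ell}m+\beta_i .
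\]
By the chain rule $\MM(m,\beta)=\MM_0m+\mathcal{B}m+\beta$, where
\[
(\MM_0m)_i=P_i\bigl[\sigma_i(\psi_i')^\ell\,m\circ\psi_i\bigr],\qquad
(\mathcal{B}m)_i=\sum_{k=1}^{\ell}P_i\bigl[u_{ik}\,(\Lambda^{-k}m)\circ\psi_i\bigr].
\]
The $u_{ik}$ are universal polynomials in $\sigma_i$, $\psi_i'$ and their derivatives up to order $\ell$, and they vanish when $\sigma_i\equiv\psi_i'\equiv1$. Hence $|u_{ik}|+|u_{ik}'|\leq C\eta$. Since $(\Lambda^{-k}m)'=\Lambda^{1-k}m-\Lambda^{-k}m$, it follows that
\begin{equation}\label{eq:B}
\|\mathcal{B}m\|+\|(\mathcal{B}m)'\|\leq C\eta\,\|m\|_\Omega .
\end{equation}

\subsubsection{The tail}

\begin{lemma}\label{lem:tail}
There is a linear map $T:\hat X\to X$ with $\MM_0T=\Id$ and $\|T\|\leq C/\eta$.
\end{lemma}

\begin{proof}
Given $f\in\hat X$, define $m_j$ on $\psi_j(U_j)$ by
\[
m_j(\psi_j(y)):=\frac{\chi_j(\re y)\,f_j(y)}{\sigma_j(y)\,\psi_j'(y)^\ell},
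\]
and let $m_j=0$ on the rest of $\Omega$. The support of $m_j$ lies over a closed $O(\varepsilon^2)$-neighborhood of $\bar\psi_j(\supp\chi_j)$. On that neighborhood $H_j>H_i$ for all $i\neq j$, by \eqref{eq:H}, (H3) and $\eta\geq c\varepsilon$. So the support of $m_j$ does not meet $\Omega\cap\partial\psi_j(U_j)$, and $m_j$ is smooth on $\Omega$. The only non-holomorphic factor is $\chi_j$, so $\tilde m:=\sum_jm_j$ satisfies $\|\tilde m\|_\Omega+\|\bar\partial\tilde m\|_\Omega\leq C\|f\|$.

We apply the formula for $\MM_0$ to $m_j$. Because $f_j$ is $2\pi/q_j$-periodic and $P_j\chi_j=1$, we have
\[
(\MM_0m_j)_j=f_j\qquad\text{and}\qquad\|\chi_j(\re\,\cdot\,)f_j\|_{U_j}=\|f_j\|_{U_j}.
\]
Now let $i\neq j$. If $\psi_i(y)=\psi_j(y')$ and $\re y'\in\supp\chi_j$, then (H3) gives
\[
\Bigl|\frac{b_i\psi_i'(y)}{b_j\psi_j'(y')}\Bigr|\leq(1-\eta)(1+O(\varepsilon^2))\leq1-\frac\eta2 .
\]
The average $P_i$ does not increase the norm, and $dA(y)=|\psi_j'(y')/\psi_i'(y)|^2dA(y')$. Consequently
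\[
b_i^{\ell-2}\|(\MM_0m_j)_i\|_{U_i}\leq(1+C_0\eta)(1-\eta/2)^{\ell-2}\,b_j^{\ell-2}\|f_j\|_{U_j}.
\]
Summing over $i\neq j$ and using \eqref{eq:ell}, we obtain $\|\MM_0\tilde m-f\|\leq(1-\eta)\|f\|$.

It remains to make $\tilde m$ holomorphic. Put
\[
v(\theta):=\frac1{2\pi}\int_{\Omega/2\pi\mathbb{Z}}\cot\Bigl(\frac{\theta-\xi}2\Bigr)\,\bar\partial\tilde m(\xi)\,dA(\xi).
\]
The kernel is the periodic version of $1/(\pi(\theta-\xi))$, so $\bar\partial v=\bar\partial\tilde m$ on $\Omega$. As $\Omega$ lies in a strip of width $Cr$, the integral of the modulus of the kernel over $\theta\in\Omega/2\pi\mathbb{Z}$ is at most $Cr|\log r|$. Thus $\|v\|_\Omega\leq Cr|\log r|\,\|f\|$.

The function $T_0f:=\tilde m-v$ belongs to $X$, and $\|T_0\|\leq C$. Since $r=\varepsilon^2$,
\[
\|\MM_0T_0-\Id\|\leq1-\eta+Cr|\log r|\leq1-\eta/2 .
\]
We take $T=T_0(\MM_0T_0)^{-1}$.
\end{proof}

\subsubsection{The finite block}

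By \eqref{eq:B} and Lemma~\ref{lem:tail}, the remainder $\mathcal{B}T$ gains a derivative, and the factors $\eta$ cancel:
\[
\|\mathcal{B}Tf\|+\|(\mathcal{B}Tf)'\|\leq C\|f\| .
\]
Let $\Phi$ be convolution in the horizontal direction with the Fej\'er kernel $F_K$ of order $K$, normalized to have integral one. Then $\|g-\Phi g\|\leq\|g'\|\int_{-\pi}^\pi|t|F_K(t)\,dt$, and this integral tends to zero as $K\to\infty$. We can therefore fix $K$, \emph{independently of $\varepsilon$}, such that
\begin{equation}\label{eq:fejer}
\|(\Id-\Phi)\mathcal{B}T\|\leq\tfrac14 .
\end{equation}

For $q_i\mid k$, let $e_{ik}\in\hat X$ have $i$-th component $e^{\ii ky}$ and all other components zero. Then
\[
\Phi\mathcal{B}Tf=\sum_i\sum_{|k|\leq K,\ q_i\mid k}\tau_{ik}(f)\,e_{ik},
\]
where the linear functionals $\tau_{ik}$ satisfy $|\tau_{ik}(f)|\leq C\|f\|$ by \eqref{eq:mean}.

For $k\neq0$ we use (H4). By admissibility, $(\LL_j-\bar\LL_j)n_{ik}$ and its first $\ell$ derivatives are $O(\varepsilon^2\varepsilon^{-1})$ on $U_j$. So for a suitable $\beta\in\mathbb{C}^M$, the element $x_{ik}:=((1+\ii k)^{-\ell}\Lambda^\ell n_{ik},\beta)$ has norm at most $C/\varepsilon$ and satisfies
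\begin{equation}\label{eq:block}
\|\MM x_{ik}-e_{ik}\|\leq C\varepsilon .
\end{equation}
For $k=0$ the same holds with $x_{i0}=(0,\beta)$, where $\beta$ is the $i$-th unit vector.

\subsubsection{Overall $Z$-bound}

We define the approximate inverse by
\[
Af:=(Tf,0)-\sum_{i,k}\tau_{ik}(f)\,x_{ik}.
\]
Then $\|A\|\leq C/\varepsilon$ and
\[
\MM Af-f=(\Id-\Phi)\mathcal{B}Tf-\sum_{i,k}\tau_{ik}(f)(\MM x_{ik}-e_{ik}).
\]
By \eqref{eq:fejer} and \eqref{eq:block},
\[
Z:=\|\Id-\MM A\|\leq\tfrac14+C\varepsilon\leq\tfrac12 .
\]

\begin{lemma}\label{lem:lin}
Let $g_i=P_ig_i$ be holomorphic on $U_i$, with $\Lambda^\ell g\in\hat X$. There is $n\in X$ such that $\LL_in=g_i+\const$ for all $i$, and $\|n\|_\Omega\leq C\varepsilon^{-1}\|\Lambda^\ell g\|$. If $g$ is real on $\mathbb{R}$, then $n$ can be chosen real on $\mathbb{R}$.
\end{lemma}

\begin{proof}
Let $(m,\beta)=A(\MM A)^{-1}\Lambda^\ell g$ and $n=\Lambda^{-\ell}m$. Then $\Lambda^\ell(\LL_in+\beta_i-g_i)=0$, and $\Lambda$ is injective. In the real case we replace $n(\theta)$ by $\frac12\bigl(n(\theta)+\overline{n(\overline\theta)}\bigr)$.
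\end{proof}

\subsection{Computing $W$}

Since $E$ contains compositions, we give up part of each strip in a Newton step.

\begin{lemma}\label{lem:W}
There is a constant $\mu>0$ with the following property. Let $(h,\varphi_1,\dots,\varphi_M)$ be $s$-admissible with residual $Y$, let $d>0$ satisfy $s-3d\geq r/2$, and put $W:=d^{-\mu}$. If $WY\leq d^2$, then there are periodic holomorphic corrections $n$ on $\Omega(s-2d)$ and $z_i$ on $U_i(s-3d)$, real on $\mathbb{R}$, such that:
\begin{itemize}
\item[(a)] $n$, $z_i$ and their first $\ell+2$ derivatives are bounded by $WY$;
\item[(b)] the domain $\Omega(s-3d)$ of the maps $\varphi_i+z_i$ lies in the domain $\Omega(s-2d)$ of the maps $\varphi_i$;
\item[(c)] $|E_i(h+n,\varphi_i+z_i)|\leq WY^2$ on $U_i(s-3d)$.
\end{itemize}
\end{lemma}

\begin{proof}
As $d\leq\varepsilon^2$, constants and fixed powers of $1/\varepsilon$ and $q_i$ can be absorbed in a factor $d^{-C}$. Let $g_i=(\LL_ih)(0)-\LL_ih$. By Lemma~\ref{lem:id}(a) and Cauchy's estimates, $|\Lambda^\ell g_i|\leq d^{-C}Y$ on $U_i(s-d)$. Lemma~\ref{lem:lin}, applied with $s-d$, yields $n$ such that every $\LL_i(h+n)$ is constant. The $\psi_i$ are bi-Lipschitz, so $\Omega(s-2d)$ has distance at least $cd$ from the complement of $\Omega(s-d)$. By \eqref{eq:mean} and Cauchy's estimates, $n$ and its first $\ell+2$ derivatives are bounded by $d^{-C}Y$ on $\Omega(s-2d)$.

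By Lemma~\ref{lem:id}(a) we now have $P_i[\varphi_i'E_i(h+n,\varphi_i)]=0$. We solve
\[
\mathcal{D}_iw_i=-\varphi_i'E_i(h+n,\varphi_i)\qquad\text{on }U_i(s-2d),
\]
where $\mathcal{D}_i$ belongs to $(h,\varphi_i)$, and set $z_i=\varphi_i'w_i$. Then $w_i$, $z_i$ and their first $\ell+2$ derivatives are bounded by $d^{-C}Y$ on $U_i(s-3d)$. This proves (a) for large $\mu$.

In particular $|z_i|\leq d^2$. For $0\leq t\leq1$, the function $\psi$ associated with $\varphi_i+tz_i$ therefore maps $U_i(s-3d)$ into $\psi_i(U_i(s-2d))$. This proves (b), and it justifies Taylor's formula along this segment. Since $E_i$ is linear in $h$, Lemma~\ref{lem:id}(b) gives
\[
E_i(h+n,\varphi_i+z_i)=E_i(h,\varphi_i)'\,w_i+D_\varphi E_i(n,\varphi_i)[z_i]+O(\sup|z_i|^2).
\]
The remainder involves three derivatives of $h+n$, which are bounded. Each of the three terms is at most $d^{-C}Y^2$, so (c) holds for large $\mu$.
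\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NK}]
We iterate Lemma~\ref{lem:W}, starting from the approximate solution, with $s_0=r$, $d_k=2^{-k}r/12$ and $s_{k+1}=s_k-3d_k$. Then $s_k\downarrow r/2$. Let $W_k=d_k^{-\mu}$ and $\vartheta_k=2^\mu W_kY_k$. As long as the iteration is defined, $\vartheta_{k+1}\leq\vartheta_k^2$.

Since $Y_0$ is negligible, so is $\vartheta_0$. For small $\varepsilon$ we thus have $\vartheta_0^{2^k}\leq d_k^2$ for all $k$, and $\sum_k\vartheta_0^{2^k}\leq2\vartheta_0\leq\varepsilon^2$. By induction, the $k$-th iterate is defined and $s_k$-admissible for every $k$.

The maps $\varphi_i$ converge on $U_i(r/2)$, and by \eqref{eq:H} the functions $h$ converge on a strip of width $cr$. The limit solves $E_i=0$. The total correction is at most $2\vartheta_0$ on strips of width $c\varepsilon^2$, so it is negligible in every $C^k(\mathbb{R})$. Finally, the limiting $\varphi_i$ are $r/2$-admissible, and Lemma~\ref{lem:lin} gives (S).
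\end{proof}

\section{Results}\label{sec:results}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We apply Theorem~\ref{thm:NK} to the approximate solution of Lemma~\ref{lem:formal}, with
\[
\nu:=N(N-1)(t_1^2-t_2^2)>0,\qquad \eta=\frac{\nu\varepsilon}{13},\qquad b_1=1,\qquad b_2=1+\frac{\nu\varepsilon}4 .
\]
Conditions (H1) and (H2) hold by construction, and (H4) follows from Lemma~\ref{lem:low}. By \eqref{eq:first2},
\begin{equation}\label{eq:ratio}
\frac{\omega_1(\theta)}{\omega_2(\theta)}=1-\nu\varepsilon\Bigl(\cos N\theta+\frac14\Bigr)+O(\varepsilon^2).
\end{equation}

Choose smooth periodic functions $\tilde\chi_1,\tilde\chi_2\geq0$ that are positive exactly where $\cos Ny<-\frac13$ and where $\cos Ny>-\frac16$, respectively. For each $y$, the angles $N(y+2\pi j/q_i)$ are $q_i$ equally spaced points on the circle. As $q_1\geq3$, for $i=1$ one of them has cosine at most $-\frac12$. As $q_2\geq2$, for $i=2$ one of them has nonnegative cosine. Hence $P_i\tilde\chi_i>0$, and we set $\chi_i=\tilde\chi_i/P_i\tilde\chi_i$.

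Up to $O(\varepsilon^2)$, the ratio \eqref{eq:ratio} is at least $1+\nu\varepsilon/12$ on $\bar\psi_1(\supp\chi_1)$ and at most $1-\nu\varepsilon/12$ on $\bar\psi_2(\supp\chi_2)$. This proves (H3).

Theorem~\ref{thm:NK} and Remark~\ref{rem:geom} now provide the table and the two caustics. As $\varepsilon\to0$, the function \eqref{eq:env} tends to $\cos\alpha_i$ in $C^2$. The $i$-th caustic is therefore convex if $\alpha_i<\pi/2$.
\end{proof}

For Theorem~\ref{thm:many} we add caustics one at a time, and we always keep an arc in reserve for those still to come. Consider an analytic table with analytic solutions $\varphi_1,\dots,\varphi_M$ of $E_i=0$, where $M\geq0$. We call this configuration \emph{extendable} if it has property (S), and if there are numbers $b_1,\dots,b_M,b_\infty>0$, smooth periodic functions $\chi_j\geq0$ with $P_j\chi_j=1$, and a closed arc $I_\infty$ of positive length, such that the following holds. With
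\[
\omega_j=b_j\psi_j'\circ\psi_j^{-1},\quad I_j=\psi_j(\supp\chi_j)\quad(1\leq j\leq M),\qquad \omega_\infty=b_\infty G\circ\varphi_\infty^{-1},
\]
we have $\kappa'\neq0$ on $I_\infty$, and
\begin{equation}\label{eq:ext}
\omega_i<\omega_j\quad\text{on }I_j,\qquad\text{for all distinct } i,j\in\{1,\dots,M,\infty\}.
\end{equation}

\begin{lemma}\label{lem:step}
Given an extendable configuration with $M$ caustics, for every sufficiently large $q$ there is an extendable configuration with the same $M$ rotation numbers and an additional convex caustic of rotation number $1/q$. As $q\to\infty$, the changes in $h,\varphi_1,\dots,\varphi_M$ tend to zero in $C^\infty$.
\end{lemma}

\begin{proof}
Let $\varepsilon=\pi/q$ and write $*$ for the index $M+1$. As approximate solution we take the given configuration together with the function $\bar\varphi_*$ of Lemma~\ref{lem:laz}. Then (H1) and (H2) hold for any constant $\eta$.

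For (H3) we keep the given $b_j$ and $\chi_j$, and take $b_*=b_\infty$. Fix a smooth periodic $\tilde\chi\geq0$ with positive mean, supported in the interior of $\varphi_\infty^{-1}(I_\infty)$. The Riemann sums $P_*\tilde\chi$ converge to that mean in $C^1$, so $\chi_*=\tilde\chi/P_*\tilde\chi$ is bounded in $C^1$. The new width is $\omega_\infty(1+O(\varepsilon^2))$. Hence \eqref{eq:ext} implies (H3) with a small constant $\eta$.

Condition (H4) is void for $i=*$, because a fixed $k\neq0$ is not divisible by large $q$. For $i\leq M$ we take $n_{ik}$ from property (S). This function does not depend on $q$, so $\bar\sigma_*\,n_{ik}\circ\bar\psi_*=\OO(1)$. By Lemma~\ref{lem:alias}, $\bar\LL_*n_{ik}$ is constant up to $\OO(e^{-cq})$. Thus (H4) holds.

Theorem~\ref{thm:NK} gives an analytic solution with $M+1$ caustics and property (S), at negligible distance from the approximate one. For the new caustic, \eqref{eq:env} tends to the given support function in $C^2$ as $q\to\infty$, so this caustic is convex.

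It remains to divide the reserved arc. Since $\kappa'\neq0$ on $I_\infty$, there are a number $\kappa_0$ and closed arcs $I',I''\subset I_\infty$ of positive length, all independent of $q$, such that $\kappa>\kappa_0$ on $I'$ and $\kappa<\kappa_0$ on $I''$. We redefine $b_*=b_\infty(1-\kappa_0\varepsilon^2)$. By \eqref{eq:kappa}, the widths of the new configuration satisfy
\[
\omega_*/\omega_\infty=1+\varepsilon^2(\kappa-\kappa_0)+O(\varepsilon^4).
\]
So $\omega_*>\omega_\infty$ on $I'$ and $\omega_*<\omega_\infty$ on $I''$. For large $q$ the arc $\psi_*^{-1}(I')$ is longer than $2\pi/q$, and we redefine $\chi_*$ so that it is supported there. We take $I''$ as the new reserved arc. All remaining inequalities in \eqref{eq:ext} are small perturbations of strict inequalities for the given configuration. The same is true of $\kappa'\neq0$, by \eqref{eq:kappaprime}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
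Let $\mathcal{U}$ be a nonempty open set of tables. It contains a table whose support function is a trigonometric polynomial. Adding a small multiple of $\sin^5\theta$ changes $R'''(0)$ but not $R(0)$, $R'(0)$ or $R''(0)$. By \eqref{eq:kappaprime} we can thus arrange that $\kappa'(0)\neq0$. This is an extendable configuration with $M=0$. We apply Lemma~\ref{lem:step} repeatedly, with $q_1<q_2<\dots$ in $Q$. Stopping after $M$ steps proves the statement on analytic tables.

To pass to the limit, fix a closed neighborhood of the initial table inside $\mathcal{U}$. When $\varphi_i$ is created, fix also a closed $C^3$-neighborhood of $(h,\varphi_i)$ on which $\varphi_i'>0$ and \eqref{eq:env} is the support function of a strictly convex curve of positive curvature. We choose $q_{M+1}$ so large that $h,\varphi_1,\dots,\varphi_M$ change by less than $2^{-M}$ in $C^M$ and stay in the interiors of these neighborhoods. Then $h$ and each $\varphi_i$ converge in $C^\infty$. The limiting table lies in $\mathcal{U}$, the equations $E_i=0$ persist by continuity, and all the caustics are convex.
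\end{proof}

\section{An alternative method: power series}\label{sec:series}

One might try to prove Theorem~\ref{thm:two} by summing the series in Lemma~\ref{lem:formal}. However, the expansion of $n\circ\psi_i$ in powers of $\varepsilon$ is accurate only at frequencies well below $1/\varepsilon$, and we do not know whether the series converges. In Section~\ref{sec:bounds} this expansion is used only for the finitely many modes $|k|\leq K$.

The series is still informative. The preprint \cite{KK} asserts that deformations of the circle which preserve the caustics $\frac12$ and $\frac1{2l+1}$ are trivial. We construct our tables for each $\varepsilon$ separately and make no claim on their regularity in $\varepsilon$. Lemma~\ref{lem:formal} shows, however, that the infinitesimal deformation $\cos N\theta$ meets no obstruction of any finite order.

Our results are compatible with the Birkhoff-Poritsky conjecture, since the sequence $q_1,q_2,\dots$ in Theorem~\ref{thm:many} is very sparse. The strips of analyticity shrink at each step, and we leave open whether an analytic non-elliptic table can have infinitely many rational caustics. We also leave open which sets of three or more prescribed rotation numbers can be realized.

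\appendix

\section{Overview of the parameters}\label{app:par}

The parameters in the proof of Theorem~\ref{thm:NK} are chosen in the following order.
\begin{itemize}
\item $\eta$ is the margin by which one strip is wider than the others. It is of order $\varepsilon$ in Theorem~\ref{thm:two} and constant in Lemma~\ref{lem:step}.
\item $\ell$ is the number of derivatives taken before inverting the tail, see \eqref{eq:ell}.
\item $K$ is the size of the finite block, see \eqref{eq:fejer}. It depends on $\ell$.
\item $\mu$ is the exponent of the loss in a Newton step, see Lemma~\ref{lem:W}.
\item $\varepsilon$ is taken small after $\ell$, $K$ and $\mu$ have been fixed. It determines the scale $r=\varepsilon^2$ of the strips.
\end{itemize}

\section{Computation of the coefficient in Lemma~\ref{lem:laz}}\label{app:kappa}

We evaluate $R$ and its derivatives at $\varphi_\infty(x)$. By \eqref{eq:E},
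\[
E(h,\varphi_\infty)=\int_{-\delta_-}^{\delta_+}R(\varphi_\infty+t)\sin t\,dt,\qquad
\delta_\pm=\alpha G\pm\alpha^2G'+\tfrac23\alpha^3G''\pm\tfrac13\alpha^4G'''+O(\alpha^5).
\]
The coefficient $E^{[5]}$ of $\alpha^5$ is a linear combination of terms $R^{(j)}$, $j\leq3$, each multiplied by derivatives of $\varphi_\infty$ of total order five. The terms containing $R'''$ or $G'''$ are
\[
\tfrac23RGG'''+\tfrac1{15}R'''G^5 .
\]
From $RG^3=\lambda$ we get $G'=-G^2R'/(3R)$. Hence $G^{(j)}/G^{j+1}$ is a polynomial in $R'/R,\dots,R^{(j)}/R$. Writing dots for polynomials in $R'/R$ and $R''/R$, we obtain
\[
G'''=G^4\Bigl(-\frac{R'''}{3R}+\dots\Bigr),\qquad E^{[5]}=RG^5\Bigl(-\frac7{45}\frac{R'''}R+\dots\Bigr).
\]
With \eqref{eq:wJ} it follows that
\[
(\kappa\circ\varphi_\infty)'=-\frac{GE^{[5]}}{2RG^3}+\Bigl(\frac{G'}{2G}\Bigr)''
=G^3\Bigl(\Bigl(\frac7{90}-\frac16\Bigr)\frac{R'''}R+\dots\Bigr).
\]
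Dividing by $G$ gives \eqref{eq:kappaprime}.

\begin{thebibliography}{99}

\bibitem{ABL} L. van der Aalst, J. B. van den Berg and J.-P. Lessard. Periodic localized traveling waves in the two-dimensional suspension bridge equation. arXiv:2405.19759, 2024.

\bibitem{ADK} A. Avila, J. De Simoi and V. Kaloshin. An integrable deformation of an ellipse of small eccentricity is an ellipse. \emph{Ann. of Math.} 184, 2016.

\bibitem{BZ} Y. Baryshnikov and V. Zharnitsky. Sub-Riemannian geometry and periodic orbits in classical billiards. \emph{Math. Res. Lett.} 13, 2006.

\bibitem{BM} M. Bialy and A. E. Mironov. The Birkhoff-Poritsky conjecture for centrally-symmetric billiard tables. \emph{Ann. of Math.} 196, 2022.

\bibitem{BMMT} A. Bolsinov, V. S. Matveev, E. Miranda and S. Tabachnikov. Open problems, questions and challenges in finite-dimensional integrable systems. \emph{Philos. Trans. Roy. Soc. A} 376, 2018.

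\bibitem{FHL} J.-L. Figueras, A. Haro and A. Luque. Rigorous computer-assisted application of KAM theory: a modern approach. \emph{Found. Comput. Math.} 17, 2017.

\bibitem{Innami} N. Innami. Convex curves whose points are vertices of billiard triangles. \emph{Kodai Math. J.} 11, 1988.

\bibitem{KK} V. Kaloshin and C. E. Koudjinan. Non co-preservation of the $1/2$ \& $1/(2l+1)$-rational caustics along deformations of circles. Preprint, 2021.

\bibitem{KS} V. Kaloshin and A. Sorrentino. On the local Birkhoff conjecture for convex billiards. \emph{Ann. of Math.} 188, 2018.

\bibitem{KZ} V. Kaloshin and K. Zhang. Density of convex billiards with rational caustics. \emph{Nonlinearity} 31, 2018.

\bibitem{KRR} C. E. Koudjinan and R. Ram\'irez-Ros. High-order persistence of resonant caustics in perturbed circular billiards. Preprint, 2025.

\bibitem{Koval} I. Koval. Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse. Preprint, 2021.

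\bibitem{Lazutkin} V. F. Lazutkin. The existence of caustics for a billiard problem in a convex domain. \emph{Math. USSR Izv.} 7, 1973.

\bibitem{LM} M. Levi and J. Moser. A Lagrangian proof of the invariant curve theorem for twist mappings. In \emph{Smooth Ergodic Theory and Its Applications}, Proc. Sympos. Pure Math. 69. Amer. Math. Soc., 2001.

\bibitem{RR} R. Ram\'irez-Ros. Break-up of resonant invariant curves in billiards and dual billiards associated to perturbed circular tables. \emph{Phys. D} 214, 2006.

\bibitem{Zhang} J. Zhang. Coexistence of period 2 and 3 caustics for deformative nearly circular billiard maps. \emph{Discrete Contin. Dyn. Syst.} 39, 2019.

\end{thebibliography}

\end{document}
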